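\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\kap}{cap}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\large ON THE NORM OF CHEBYSHEV POLYNOMIALS\\ FOR A SYSTEM OF CONTINUA}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
Andrievskii proved that the norm of the $n$-th Chebyshev polynomial of a finite
union $K$ of continua is $O(\log n)\kap(K)^n$, and that the logarithm can be
dropped when the components are quasidisks or quasiconformal arcs. We obtain
both results by one elementary argument, which shows that the logarithm can
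always be dropped. His estimate for uniformly perfect sets also receives a
short proof.

\section{Introduction and main results}

Throughout, $K\subset\C$ is a compact set of positive logarithmic capacity
$\kap(K)$ whose complement $\Om:=\ov{\C}\setminus K$ is connected. The Chebyshev
polynomial $T_n$ is the monic polynomial of degree $n\ge1$ with the least uniform
norm $\|T_n\|_K$. The ratio
$$
t_n(K):=\frac{\|T_n\|_K}{\kap(K)^n}
$$
is never less than $1$, and our concern is how large it can be. A survey of this
problem is given in \cite{rub}.

Suppose first that $K$ is a union of pairwise disjoint continua,
\begin{equation}\label{1.1}
K=K^1\cup\dots\cup K^m,\qquad \operatorname{diam}(K^j)>0.
\end{equation}
The bound $t_n(K)=O(1)$ is due to Widom \cite{wid} for smooth components, to Totik
and Varga \cite{totvar} for piecewise smooth ones, and to Andrievskii \cite{and16}
for quasismooth ones. In \cite[Theorem 1]{and17} Andrievskii showed that
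$t_n(K)=O(\log n)$ for every set (\ref{1.1}). In \cite[Theorems 2 and 4]{and17} he
obtained $t_n(K)=O(1)$ for quasidisks and quasiconformal arcs and, more generally,
for piecewise quasiconformal components whose complements are John domains.
All three theorems are contained in the following one.

\begin{thm}\label{th1}
Let $K$ be as in \eqref{1.1} and lie in an open disk of radius $R$. Then
\begin{equation}\label{1.2}
t_n(K)\le 10^4\left(\frac{4R}{\kap(K)}\right)^{m-1},\qquad n\ge1.
\end{equation}
If $m=1$, then $t_n(K)\le 56e<153$ for all $n\ge1$.
\end{thm}

The question whether $t_n(K)$ can be unbounded for a continuum goes back to
Pommerenke (see \cite[Section 1]{and17}), and for sets (\ref{1.1}) it is still listed as
open in \cite{lah}. Theorem \ref{th1} answers it in the negative. In particular, it
rules out the unpublished example attributed to Wrase, whose proof could not be
traced in \cite{and17}. The exponent $m-1$ in (\ref{1.2}) cannot be lowered. Indeed,
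for $K=\{z:|z^m-1|\le r\}$, $0<r<1$, we may take $R=2$, while $\kap(K)=r^{1/m}$ and
$\|T_{m-1}\|_K\ge1$, because the average of $zT_{m-1}(z)$ over the $m$-th roots of
unity is $1$.

The proofs in \cite{and17} construct a polynomial from Widom's multiple-valued
functions, Dzjadyk kernels and Walsh's approximation theorem, and then estimate it
by distortion theorems for conformal and quasiconformal mappings. For a single
quasidisk, Andrievskii and Nazarov \cite{andnaz} found a second proof, which
discretizes the equilibrium measure and again uses quasiconformal distortion. It
also places the zeros on $K$, which our method does not do.

We construct no polynomial. Instead we take the measure that solves the dual
extremal problem and study a primitive $G$ of its Cauchy transform. The Dirichlet
integral of $G$ over a domain where $|G|\le\la$ turns out to be $O(\la)$. Since $G$
has a zero of order about $n$ at infinity, this forces $G$ to be typically of size
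$O(1/n)$ near $K$, and the theorem follows. The geometry of $K$ plays no role.

Several ingredients are borrowed. The duality is classical \cite{rivsha}, and it
was recently used in \cite{berw} to estimate $t_n(K)$ from below. Stopping a
function at a given level to get a weak type inequality, as in Lemma \ref{lem3}, is
a standard device of Hardy space theory (cf.\ \cite{bgs}). The count of noncrossing
chords in Lemma \ref{lem1} is of the kind familiar from van Kampen diagrams. Our
polynomial $Q$ in Section 3 removes periods, as the auxiliary points of \cite{wid} do.

If $K$ has infinitely many components, then $t_n(K)$ can grow at any subexponential
rate \cite{gonhat}. It stays bounded for Parreau--Widom subsets of $\R$ \cite{csz}.
Recall that $K$ is uniformly perfect if, for some $\gamma\in(0,1)$, every annulus
$\{\z:\gamma r\le|\z-z|\le r\}$ with $z\in K$ and $0<r<\operatorname{diam}(K)$ meets $K$.
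The same duality gives a short proof of \cite[Theorem 3]{and17}, which we restate.

\begin{thm}\label{th2}
If $K\subset\R$ is uniformly perfect, then $t_n(K)=O(n^c)$ as $n\to\infty$, for some
$c=c(K)>0$.
\end{thm}

We write $g$ for the Green function of $\Om$ with pole at infinity, so that
$g(z)=\log|z|-\log\kap(K)+o(1)$ as $z\to\infty$; see \cite{ran} for the basic facts of
potential theory. The distance from $z$ to $K$ is $d(z,K)$, the total variation of a
complex measure $\sigma$ is $\|\sigma\|$, and $dA$ is area measure. A domain is called
\emph{smooth} if it is bounded by finitely many disjoint analytic Jordan curves.

\section{The basic area estimates}

If $G=x+iy$ is analytic on and inside a positively oriented curve $L$, then
$\int_Lx\,dy$ is the area of the image, counted with multiplicity, and so is
nonnegative. The first lemma shows that this survives, up to a linear error,
when $G$ is bounded and only close in variation to an analytic function.

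\begin{lem}\label{lem1}
Let $\Delta$ be the interior of a positively oriented analytic Jordan curve $L$. Let
$H$ be analytic on $\ov\Delta$, and let $G=x+iy$ be a $C^1$ function on $L$ with
$|G|\le\la$, where $\la>0$. Then
$$
\int_Lx\,dy\ge-28\la V,\qquad V:=\int_L|d(H-G)|.
$$
\end{lem}

\begin{proof}
Write $H=X+iY$ and $H-G=\xi+i\eta$. Divide $L$ into $N\le1+V/\la$ arcs
$L_1,\dots,L_N$, on each of which $H-G$ has variation at most $\la$. Let $\xi_j$ be the
value of $\xi$ at the initial point of $L_j$, and $Y_j$ the value of $Y$ at its terminal
point. On $L_j$ we have $|X-\xi_j|\le2\la$, and the oscillation of $Y$ is at most
$3\la$. Put
$$
S:=\sum_{j=1}^N\int_{L_j}(X-\xi_j)\,dY.
$$
Since $x=X-\xi$ and $y=Y-\eta$, integration by parts gives
$$
\int_Lx\,dy=S-\sum_{j=1}^N\int_{L_j}(Y_j-Y)\,d\xi-\int_Lx\,d\eta\ge S-4\la V.
$$
It is therefore enough to prove that
\begin{equation}\label{2.1}
S\ge-24\la^2(N-1).
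\end{equation}

We may assume that $H$ is not constant. By the maximum principle, a level set
$\{z\in\ov\Delta:Y(z)=s\}$ contains no closed curve. Hence, for all but finitely
many $s$, it consists of finitely many disjoint crosscuts of $\Delta$ which meet $L$
transversally and avoid the division points. We call them \emph{chords} and direct
each of them so that $X$ increases along it. By the Cauchy--Riemann equations,
$Y>s$ on the left of a chord. Thus $Y$, as a function on $L$, is decreasing at the
initial point of a chord and increasing at its terminal point. To a chord going
from $p\in L_i$ to $q\in L_j$ assign the weight
$$
\kappa:=(X(q)-\xi_j)-(X(p)-\xi_i).
$$
Taking $s=Y$ as the variable of integration, we see that $S$ is the integral over
$s$ of the total weight of the chords of level $s$. Moreover,
\begin{equation}\label{2.2}
\kappa\ge\xi_i-\xi_j\qquad\text{and}\qquad\kappa\ge-4\la.
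\end{equation}
In particular, chords with both ends on the same arc have nonnegative weight.

Fix $i\ne j$, and list the chords of level $s$ that connect $L_i$ with $L_j$ in the
order of their ends on $L_i$. \emph{Their directions alternate.} Indeed, let
$p,p'\in L_i$ be the ends of two consecutive ones. Any chord of level $s$ with an end
on $L_i$ between $p$ and $p'$ is enclosed by these two chords. It cannot reach $L_j$, so
both its ends lie between $p$ and $p'$. Hence $Y-s$ changes sign an even number of
times between $p$ and $p'$, and $dY$ has opposite signs at these two points.

By the first inequality in (\ref{2.2}), two chords of opposite directions in this
list have nonnegative total weight. By the second, the whole list has weight at
least $-4\la$. The list is empty unless $s\in Y(L_i)$, which is an interval of
length at most $3\la$. So the pair $\{i,j\}$ contributes at least $-12\la^2$ to $S$.

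Finally, distinct chords do not meet, whatever their levels. Hence the pairs
$\{i,j\}$, $i\neq j$, that are connected by some chord correspond to sides and
noncrossing diagonals of a convex $N$-gon. There are at most $2N-3$ of them if
$N\ge2$, and none if $N=1$. This proves (\ref{2.1}).
\end{proof}

Now let $K$ be as in (\ref{1.1}), and let $\sigma$ be a complex measure on $K$ with
\begin{equation}\label{2.3}
\|\sigma\|\le1,\qquad\sigma(K^1)=\dots=\sigma(K^m)=0.
\end{equation}
The winding number of a closed curve in $\Om\setminus\{\infty\}$ is constant on each
$K^j$, so the Cauchy transform of $\sigma$ has no periods. It is also $O(z^{-2})$ at
infinity. Thus there is a single-valued analytic function $G$ in $\Om$ with
\begin{equation}\label{2.4}
G'(z)=\int\frac{d\sigma(\z)}{z-\z},\qquad G(\infty)=0.
\end{equation}

\begin{lem}\label{lem2}
Let $D$ be a smooth domain with $\infty\in D$ and $\ov D\subset\Om$. If the function
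\eqref{2.4} satisfies $|G|\le\la$ on $\partial D$, then
$$
\int_D|G'|^2\,dA\le56\pi\la.
$$
\end{lem}

\begin{proof}
Let $\Delta$ be one of the Jordan domains that make up $\C\setminus\ov D$, and let $L$ be
its boundary. Map $\Delta$ conformally onto the unit disk by $\varphi$, which extends
analytically across $L$. For $\z\in K\cap\Delta$ put
$B_\z:=(\varphi-\varphi(\z))/(1-\ov{\varphi(\z)}\varphi)$. The only pole of $B_\z'/B_\z$ in
$\ov\Delta$ is at $\z$, with principal part $1/(z-\z)$. Therefore
$$
G'(z)-\int_{K\cap\Delta}\frac{B_\z'(z)}{B_\z(z)}\,d\sigma(\z)
$$
extends analytically from $L$ to $\ov\Delta$. Let $H$ be its primitive there. Each $B_\z$
maps $L$ one-to-one onto the unit circle, whence
$$
\int_L|d(H-G)|\le\int_{K\cap\Delta}\int_L\left|\frac{dB_\z}{B_\z}\right|d|\sigma|(\z)
=2\pi|\sigma|(K\cap\Delta).
$$
With $G=x+iy$, Green's formula and Lemma \ref{lem1} now give
$$
\int_D|G'|^2\,dA=-\sum_\Delta\int_{\partial\Delta}x\,dy\le28\la\cdot2\pi\|\sigma\|.
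\qedhere
$$
\end{proof}

\section{Chebyshev polynomials for a finite union of continua}

We first convert Lemma \ref{lem2} into a pointwise bound.

\begin{lem}\label{lem3}
Let $K\subset\{z:|z|<R\}$ be as in \eqref{1.1}, and let $G$ be given by \eqref{2.3}
and \eqref{2.4}. If $G$ has a zero of order $k\ge1$ at infinity, then
\begin{equation}\label{3.1}
\lim_{z\to\infty}|G(z)|e^{kg(z)}\le\frac{56e}{k},\qquad
\sup_{|z|\ge2R}|G(z)|e^{kg(z)}\le\frac{56e^3}{k}.
\end{equation}
\end{lem}

\begin{proof}
Put $M:=56/k$. Let $D$ and $\la$ be as in Lemma \ref{lem2}, and let $g_D$ and $\omega_D$ be
the Green function and the harmonic measure of $D$ with pole at infinity. The function
$|G|^2e^{2kg_D}$ is smooth on $\ov D$ and subharmonic in $D$, infinity included. Its
outward flux through $\partial D$ is therefore nonnegative. Since $\nabla^2|G|^2=4|G'|^2$
and the outward normal derivative of $g_D$ is $-2\pi\,d\omega_D/|dz|$, this flux equals
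$$
4\int_D|G'|^2\,dA-4\pi k\int_{\partial D}|G|^2\,d\omega_D.
$$
By Lemma \ref{lem2} we obtain
\begin{equation}\label{3.2}
\int_{\partial D}|G|^2\,d\omega_D\le M\la.
\end{equation}

The components of $K$ are nondegenerate, so $g$ tends to $0$ at $\partial\Om$. Fix a
noncritical value $\eps>0$ of $g$, so small that the smooth domain
$\Om_\eps:=\{z\in\Om:g(z)>\eps\}$ contains $\{|z|\ge R\}$. For $\la>0$ let $w_\la(z)$ be the
harmonic measure in $\Om_\eps$ of the set $\{\z\in\partial\Om_\eps:|G(\z)|>\la\}$. We claim that
\begin{equation}\label{3.3}
w_\la(\infty)\le M/\la.
\end{equation}
Let $U$ be the component of $\{z\in\Om_\eps:|G(z)|<\la\}$ that contains infinity, and exhaust
it by smooth domains $D\ni\infty$. The harmonic functions in these domains with boundary
values $|G|^2$ increase to a harmonic function $h\ge|G|^2$ in $U$, and $h(\infty)\le M\la$ by
(\ref{3.2}). Consider a point $p\in\partial U$. If $|G(p)|=\la$, then $\liminf h\ge\la^2$ at
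$p$. Otherwise $p\in\partial\Om_\eps$ and $|G(p)|<\la$, so that $w_\la\to0$ at $p$. By the maximum
principle, $\la^2w_\la\le h$ in $U$, and (\ref{3.3}) follows.

Let $u$ be the harmonic function in $\Om_\eps$ with boundary values $\log^+(|G|/M)$.
By (\ref{3.3}),
$$
u(\infty)=\int_M^\infty w_\la(\infty)\,\frac{d\la}{\la}\le1.
$$
Harnack's inequality in $\{|z|>R\}$ then gives $u(z)\le3$ for $|z|\ge2R$. The function
$\log(|G|/M)+k(g-\eps)$ is subharmonic in $\Om_\eps$, infinity included, and does not
exceed $u$ on the boundary. Hence it does not exceed $u$ in $\Om_\eps$. Letting $\eps\to0$,
we get (\ref{3.1}).
\end{proof}

Next we pass to the dual problem; this step is valid for any $K$. The number
$\|T_n\|_K$ is the distance in $C(K)$ from $z^n$ to the polynomials of degree less than $n$.
By the Hahn--Banach and Riesz theorems, there is a complex measure $\mu$ on $K$ with
$\|\mu\|=1$ that annihilates these polynomials and satisfies $\int\z^n\,d\mu(\z)=\|T_n\|_K$.
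Consequently,
\begin{equation}\label{3.4}
f(z):=\int\frac{d\mu(\z)}{z-\z}=\frac{\|T_n\|_K}{z^{n+1}}+O(z^{-n-2}),\qquad z\to\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
After a translation, $K\subset\{|z|<R\}$, and so $\kap(K)\le R$.

If $m=1$, then $\sigma:=\mu$ satisfies (\ref{2.3}), and $G(z)=-\|T_n\|_K/(nz^n)+O(z^{-n-1})$ by
(\ref{3.4}). The first inequality in (\ref{3.1}), with $k=n$, says exactly that
$t_n(K)\le56e$.

Let $m\ge2$. For $n<m$, the polynomial $z^n$ already gives (\ref{1.2}), so assume that $n\ge m$.
Choose a polynomial $Q$ of degree $l\le m-1$ with $\|Q\|_K=1$ that satisfies the $m-1$
linear conditions
$$
\int_{K^j}Q\,d\mu=0,\qquad j=1,\dots,m-1.
$$
As $l<n$, the integral of $Q$ over all of $K$ vanishes as well. Thus $d\sigma:=Q\,d\mu$
satisfies (\ref{2.3}). Since $(Q(z)-Q(\z))/(z-\z)$ is a polynomial in $\z$ of degree less
than $n$, the function (\ref{2.4}) has derivative $G'=Qf$. It therefore has a zero of order
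$k:=n-l$ at infinity.

The function $g+\log\kap(K)$ is the integral of $\log|z-\z|$ against the equilibrium
measure of $K$. Hence $|\nabla g|\le1/R$ for $|z|\ge2R$, and the mean of $g$ over the circle
$|z|=3R$ is $\log(3R/\kap(K))$. By (\ref{3.1}) and Cauchy's estimate in disks of radius $R/k$,
\begin{equation}\label{3.5}
|Q(z)f(z)|\le56e^4R^{-1}e^{-kg(z)},\qquad|z|=3R.
\end{equation}
Take geometric means over this circle. That of $|f|$ is at least $\|T_n\|_K(3R)^{-n-1}$,
because $\log|z^{n+1}f|$ is subharmonic in $\{|z|>R\}$, infinity included. That of $|Q|$ is at
least $(3/4)^l$, because each factor $z-a$ of $Q$ has geometric mean
$\max(3R,|a|)\ge\frac34\|z-a\|_K$. Thus (\ref{3.5}) yields
$$
\left(\frac34\right)^l\frac{\|T_n\|_K}{(3R)^{n+1}}\le\frac{56e^4}{R}\left(\frac{\kap(K)}{3R}\right)^{n-l},
$$
that is, $t_n(K)\le168e^4(4R/\kap(K))^l$. Since $168e^4<10^4$ and $l\le m-1$, this proves
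(\ref{1.2}).
\end{proof}

\section{Chebyshev polynomials for uniformly perfect sets}

We use one classical fact, which is also needed in \cite{and17}. If $K$ is uniformly perfect,
then there are constants $c_1,\alpha>0$ such that
\begin{equation}\label{4.1}
g(z)\le c_1\,d(z,K)^\alpha,\qquad z\in\Om\setminus\{\infty\};
\end{equation}
see \cite[Lemma 4.1]{jerken} or \cite[p.~119]{garmar}.

\begin{proof}[Proof of Theorem \ref{th2}]
Let $f$ be as in (\ref{3.4}). On the level set $\{g=1/n\}$, inequality (\ref{4.1}) gives
$$
|f(z)|\le\frac1{d(z,K)}\le(c_1n)^{1/\alpha}.
$$
The function $\log|f|+(n+1)g$ is subharmonic in $\{g>1/n\}$, and its value at infinity is
$\log(t_n(K)/\kap(K))$. By the maximum principle,
$$
t_n(K)\le e^2\kap(K)\,(c_1n)^{1/\alpha}.
\qedhere
$$
\end{proof}

The assumption $K\subset\R$ was not used, so the last estimate holds for every planar set
that satisfies (\ref{4.1}).

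\end{document}
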